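# Exact reduction of the Gross-Pitaevskii coupling constant to a two-body problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the coupling constant of a dilute Bose gas with $d=3$, $2$ or $1$ unconfined directions is fixed by one number, the scattering length of two particles in the trap. The interaction may have a hard core, and its range may be comparable to the width of the trap. The energy density differs from that of a $d$-dimensional reference gas by $O(\rho^3)$, $O(\rho^3\ln^2\rho)$ and $O(\rho^6)$, respectively. The proof shows that the pair wave function in the medium factorizes at short distances, with an error independent of the height of the potential. As consequences, Wu's third-order upper bound extends to hard spheres, the quasi-2D gas agrees with hard disks to all logarithmic orders, and the second correction to the Tonks-Girardeau energy is universal.

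## I. INTRODUCTION

In units $\hbar=2m=1$, the Gross-Pitaevskii (GP) functional reads

$$E=\int dx\,\Big[|\nabla\phi|^2+V_{\rm ext}|\phi|^2+\tfrac12 g|\phi|^4\Big].\tag{1}$$

Its coupling constant is fixed by the energy density $e(\rho)$ of the uniform gas through $g(\rho)=2e(\rho)/\rho^2$. Cherny and Brand [1] proposed to calculate $g$ from the bare potential by coupling the order parameter to a pair wave function. They replace the two-body density matrix by a single product of pair functions. In tight traps they also use a product ansatz for the pair function near contact. Neither step has an error estimate, and the resulting constants differ from those of the two-body calculations [2,3].

Rigorous results have since been obtained separately in each dimension. In three dimensions the leading term [4] and the Lee-Huang-Yang correction [5,6] are known. The upper bound for hard cores was completed in 2026 [7], with an error $O(\rho^{5/2+\eta})$ for a small $\eta>0$. Wu's next term [8] is known as an upper bound for square-integrable potentials [9], which excludes hard cores. In two dimensions the energy is known through the first logarithmic correction [10]. In one dimension the first correction to the Tonks-Girardeau energy was proved in Ref. [11], where the universality of the second is posed as an open problem. For confined three-dimensional gases, the known reductions [12] and the second-order result in the GP scaling [13] require a scattering length much smaller than the width of the trap.

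Our purpose is to turn the scheme of Ref. [1] into a controlled one. We do not expand the energy. We compare two gases directly, by deforming one potential into the other at fixed scattering length. The change in energy is then governed by the deviation of the pair function from the two-body solution, and this deviation can be bounded.

Factorization at short distances is a familiar physical idea. It underlies Ref. [1] and Tan's contact relations [14], and the orders at which universality should fail have been predicted [15]. Our bounds on correlation functions build on the Hoffmann-Ostenhof inequality and the heat-kernel argument of Lieb and Seiringer [16], and on the cell method of Lieb and Yngvason [4]. To my knowledge, Theorems 1 and 2 below are new.

Section II states and proves these theorems. Section III applies them in each dimension, and Sec. IV gives the interaction energy. The appendices contain the two-body estimates and the bounds on correlation functions.

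## II. COUPLING CONSTANT AND PAIR WAVE FUNCTION

### A. Model and results

A particle has coordinate $r=(x,z)$. Here $x$ lies in a $d$-dimensional torus of side $L$, and $z$ lies in the cross section of the trap. The cross section is a single point if $d=3$ or if the gas is strictly low-dimensional.

We subtract the zero-point energy and divide wave functions by the transverse ground state $\phi_0(z)$. The transverse Hamiltonian becomes a diffusion operator $\mathcal L$, and all $z$ integrals use the probability measure $\phi_0^2dz$. We assume that, for some $\gamma>0$,

$$|e^{-t\mathcal L}(z,z')-1|\le Ce^{-\gamma t},\qquad t\ge1.\tag{2}$$

This holds for any bounded potential on an interval or a smooth bounded connected domain, with Dirichlet or Neumann walls. It also holds for periodic cross sections and for the potentials $|z|^p$, $p>2$ [17].

Let $q=(x,z_1,z_2)$ with $x=x_1-x_2$, and let $\langle x\rangle=1+|x|$. The interaction $V(q)\in[0,\infty]$ is measurable, is not zero almost everywhere, and vanishes for $|x|>R$. It is symmetric under exchange of the particles and, for $d\ge2$, under rotations of $x$. Every nonzero isotropic repulsive potential of finite range qualifies. The Hamiltonians are

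$$H_N=\sum_i(-\Delta_{x_i}+\mathcal L_i)+\sum_{i<j}V(q_{ij}),\qquad h=h_0+V,\quad h_0=-2\Delta_x+\mathcal L_1+\mathcal L_2.\tag{3}$$

The potential is periodized in $H_N$, whereas $h$ acts on all $x\in\mathbb R^d$. We write $E_N$ for the ground-state energy and $e(\rho)$ for the thermodynamic limit of $E_N/L^d$ at $\rho=N/L^d$.

A bar denotes the average over rotations of $x$ for $d\ge2$, and over exchange for $d=1$. A function with $\bar v=v$ is called $s$-wave. The average over $z_1,z_2$ is denoted by $\Pi$.

For bounded $V$, the equation $hf=0$ has a unique polynomially bounded $s$-wave solution such that, for $|x|\ge R$,

$$\Pi f=F_a(|x|),\qquad F_a(r)=1-\frac ar,\quad \ln\frac ra,\quad r-a\qquad(d=3,2,1).\tag{4}$$

This defines the scattering length $a\le R$ in the trap (Appendix A). All transverse modes contribute to it. For unbounded $V$, $a$ is the increasing limit of the scattering lengths of $\min(V,k)$.

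Let $e_a(\rho)$ be the energy density of $d$-dimensional hard spheres, disks or rods of diameter $a$. For $d=1$ and $a<0$ we use the Lieb-Liniger gas with potential $-(4/a)\delta(x)$, and for $a=0$ impenetrable points.

Throughout, constants depend only on the trap, on $R$, and on a lower bound for $a$, taken positive if $d\ge2$. In particular, **they do not depend on $\sup V$**.

**Theorem 1.** For sufficiently small $\rho$,

$$|e(\rho)-e_a(\rho)|\le C\times\begin{cases}\rho^3,&d=3,\\ \rho^3\ln^2\rho,&d=2,\\ \rho^6,&d=1.\end{cases}\tag{5}$$

To formulate the factorization, fix a small chemical potential $\mu>0$ and set

$$n=\mu,\quad \mu|\ln\mu|,\quad \sqrt\mu;\qquad\qquad \delta=n^3,\quad n^3\ln^2n,\quad n^6\qquad(d=3,2,1).\tag{6}$$

Let $V$ be bounded and let $L\ge L_0(\mu)$ be large. Choose $N$ to maximize $\mu N-E_N$, and let $\Psi>0$ be the normalized ground state. The pair function is the vector

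$$\psi(q)=\sqrt{N(N-1)}\;\Psi\big(X+\tfrac x2,z_1;\,X-\tfrac x2,z_2;\,r_3,\dots,r_N\big)\tag{7}$$

in the Hilbert space of the variables $X,r_3,\dots,r_N$, with measure $dX/L^d$ for the centre of mass. By translation invariance, $\rho_2(q)=\|\psi(q)\|^2$ is the pair density.

**Theorem 2.** There is a number $0\le\mathcal C\le C\delta/\mu$ such that, for $|x|,|x'|\le2R$,

$$\langle\bar\psi(q),\bar\psi(q')\rangle=\mathcal Cf(q)f(q')+O(\delta),\qquad \|\psi(q)-\bar\psi(q)\|^2=O(\delta).\tag{8}$$

Moreover, in the same region,

$$2fw\le\bar\rho_2-\mathcal Cf^2\le C\delta f^{3/2}\tag{9}$$

for a function $w$ with $\sup|w|+\int V|w|\,dq\le C\delta$.

Equation (8) is the rank-one approximation of Ref. [1], for pairs with a common centre of mass, now with an error bound. Equation (9) controls the region where $V$ is large and $f$ is small.

### B. Correlation functions at low density

Define

$$u_k(r_1,\dots,r_k)=\sqrt{N!/(N-k)!}\;\|\Psi(r_1,\dots,r_k,\cdot)\|,$$

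with $u_k=0$ for $k>N$. The choice of $N$ implies $E_N-E_{N-k}\le k\mu$.

Write $\Psi=e^{-t(H_N-E_N)}\Psi$ as a Feynman-Kac expectation $\mathbb E$ over free paths. Tag $k$ particles and replace all their interactions by a weight $\chi\ge0$ that depends only on their paths. For fixed tagged paths, the other particles evolve under $e^{-tH_{N-k}}$, whose norm is $e^{-tE_{N-k}}$. Minkowski's inequality gives

$$\sqrt{\tfrac{N!}{(N-k)!}}\;\Big\|e^{tE_N}\mathbb E\big[\chi\, e^{-\int_0^tV_{\rm untagged}}\Psi({\rm end})\big]\Big\|\le e^{k\mu t}\,\mathbb E[\chi\,u_k({\rm end})],\tag{10}$$

where the norm is over the untagged coordinates. In particular,

$$u_k\le e^{k\mu t}e^{-tH_k}u_k.\tag{11}$$

Appendix B derives from this the pointwise bounds

$$u_k\le Cn^{k/2}\ \ (k\le4),\qquad u_k\le Cn^{k/2}\sigma\ \ (k=3,4),\qquad u_2\le Cn^2\langle x\rangle\ \ (d=1).\tag{12}$$

Here $\sigma=1$ for $d\ge2$. For $d=1$, $\sigma=\mu(1+{\rm diam}\{x_1,x_2,x_3\})^2$, with any lifts of the coordinates to $\mathbb R$.

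### C. Pair wave function in the medium

The Schrödinger equation takes the form

$$(h+A-2\mu+W)\psi=0,\qquad A=-\tfrac12\Delta_X+H_{N-2}-E_N+2\mu\ge0.\tag{13}$$

The potential $W\ge0$ contains the interactions of the pair with the other particles and the periodic images of $V(q)$. The operators $h$ and $A$ commute. Put

$$U_t=e^{-t(h+A-2\mu)},\qquad D_t=U_t\psi-\psi.$$

Let $T$ be the largest power of two below $1/n$ for $d\ge2$, or below $1/\mu$ for $d=1$. Then $\mu T\le1$. We first estimate $D_t$ for $1\le t\le T$.

The vector $D_t\ge0$ is the Feynman-Kac expression for $U_t\psi$ with the extra factor $1-e^{-\int W}$. This factor vanishes unless one of two events occurs:

- the relative coordinate reaches $|x|\ge L-R$;
- some particle $j\ge3$ *hits* the pair, meaning that $x_j$ comes within $R$ of $x_1$ or $x_2$.

The first event contributes at most $Cn(t+x^2)/L^2$ to the norm. For large $L$ this is absorbed in the bounds below.

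For a third particle starting at $y$, let $p(y)=\mathbb E[1_{\rm hit}\,\sigma({\rm end})]$. Let $\varrho$ be its initial distance in the free directions from the nearer member of the pair. The Brownian hitting probabilities give

$$p(y)\le Ce^{-\varrho^2/Ct}\times\begin{cases}\min(1,R/\varrho),&d=3,\\ 1,&d=2,\\ \mu(t+x^2),&d=1.\end{cases}\tag{14}$$

For $d=1$ we used the Cauchy-Schwarz inequality: after a hit, the final diameter is at most $|x|+R$ plus a multiple of the maximal displacements. Sums over lifts of $y$ change only the constants, since $L^2\ge t$.

Bound $1-e^{-\int W}$ by the sum over $j$ of the hitting indicators, and expand $\|D_t\|^2$ at fixed $X$ as a double sum over $j,j'$. For $j=j'$ apply Eq. (10) with three tagged particles, and for $j\ne j'$ with four. By Eq. (12),

$$\|D_t(q)\|^2\le Cn^3\int p^2\,dy+Cn^4\Big(\int p\,dy\Big)^2.$$

Inserting Eq. (14) and using $t\le T$, we find

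$$\|D_t(q)\|\le Cb(t)\Big(1+\frac{x^2}t\Big),\qquad b(t)=\begin{cases}n^{3/2}t^{1/4}+n^2t,&d=3,\\ n^{3/2}t^{1/2},&d=2,\\ n^{7/2}t^{5/4},&d=1.\end{cases}\tag{15}$$

The same argument with a single tagged third particle gives, for $s\le1$ and $|x'|\le2R$,

$$0\le\langle\psi(q'),D_s(q)\rangle\le C\delta\langle x\rangle^4.\tag{16}$$

Indeed, the main term is bounded by $Cn^{3/2}\int u_3(r_1',r_2',y)\,p(y)\,dy$, with Eq. (14) taken at $t=1$. This is $O(n^3)$ for $d\ge2$ and $O(n^3\mu^2\langle x\rangle^4)$ for $d=1$.

Since $U_tD_t=U_{2t}\psi-U_t\psi$, we have the exact decomposition

$$\psi=U_T\psi-D_1-\sum_{t=1,2,4,\dots,T/2}U_tD_t.\tag{17}$$

Apply $J=\min(1,A)^{1/2}$ to it and use $\|Je^{-tA}\|\le t^{-1/2}$. We also have $e^{-th}(1+x^2/t)\le C\langle x\rangle^2$, with an additional factor $t^{-1/2}$ for $d=1$ by Eq. (A4). With $\nu=\tfrac12$ for $d\ge2$ and $\nu=1$ for $d=1$, this yields

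$$\|J\psi(q)\|\le C\langle x\rangle^2\Big[nT^{-\nu}+b(1)+\sum_t t^{-\nu}b(t)\Big]\le C\sqrt\delta\,\langle x\rangle^2.\tag{18}$$

The dyadic sum is $O(n^{3/2})$ for $d=3$, $O(n^{3/2}|\ln n|)$ for $d=2$, and $O(n^3)$ for $d=1$. This is the origin of the three orders in Eq. (5).

For $d=1$ we have $\psi=\bar\psi$. For $d\ge2$, take $q,q'$ related by a rotation, with $|x|\le2R$. The reflection that exchanges $x$ and $x'$ leaves $h$ invariant. Paths touching the mirror therefore cancel in $(e^{-th}\varphi)(q)-(e^{-th}\varphi)(q')$, as in the reflection coupling [18]. The remaining paths satisfy

$$\mathbb E[1+x_t^2/t;\ \text{no touch}]\le Ct^{-1/2}.$$

Hence Eq. (17) bounds $\|\psi(q)-\psi(q')\|$ by a constant times the bracket in Eq. (18). This proves the second statement of Eq. (8).

For the first statement, fix $|x'|\le2R$ and put $v(q)=\langle\bar\psi(q),\bar\psi(q')\rangle$. For $s\le1$,

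$$v-e^{-sh}v=e^{-sh}\big\langle(e^{-s(A-2\mu)}-1)\bar\psi(\cdot),\bar\psi(q')\big\rangle-\langle\bar D_s,\bar\psi(q')\rangle.$$

Since $|e^{-s(A-2\mu)}-1|\le C(\mu+J^2)$, Eqs. (12), (16) and (18) bound the right side by $C\delta\langle x\rangle^4$. Thus $\tilde v=\int_0^1e^{-sh}v\,ds$ satisfies

$$|v-\tilde v|+|h\tilde v|\le C\delta\langle x\rangle^4.$$

By Eq. (A3), $v(q)=c(q')f(q)+O(\delta)$ for $|x|\le2R$.

Choose a point $q_0$ with $|x_0|=2R$, where $f$ is bounded below by Eq. (A1), and set

$$\mathcal C=\|\bar\psi(q_0)\|^2/f(q_0)^2.$$

Use the representation of $v$ twice, together with its symmetry in $q,q'$. This gives Eq. (8). The bound $\mu\mathcal C\le C\delta$ follows from Eq. (12).

### D. Behaviour inside the core

We now prove Eq. (9). On the boundary $|x|=2R$, Eq. (8) gives $\bar\rho_2\le(\mathcal C+C\delta)f^2$.

Let $\tau$ be the exit time from $|x|<2R$, and let $\mathbb E'$ include the weight $e^{-\int_0^\tau V}$. The time $\tau$ has a bounded exponential moment. Optional stopping and Eq. (11) give

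$$f(q)=\mathbb E'f(q_\tau),\qquad u_2(q)\le\mathbb E'[e^{2\mu\tau}u_2(q_\tau)].$$

By the Cauchy-Schwarz inequality, $\rho_2(q)\le f(q)\,\mathbb E'[e^{4\mu\tau}(\rho_2/f)(q_\tau)]$. Taking the $s$-wave average, we obtain

$$\bar\rho_2\le(\mathcal C+C\delta)f\,\mathbb E'[e^{4\mu\tau}f(q_\tau)]\le(\mathcal C+C\delta)f\,\big(f+C\mu\sqrt f\big).$$

The last step uses Cauchy-Schwarz again, with $\mathbb E'(e^{4\mu\tau}-1)^2\le C\mu^2$ and $\mathbb E'f(q_\tau)^2\le Cf(q)$. This proves the upper bound in Eq. (9).

For the lower bound, put

$$\Phi=e^{-A}\bar\psi(q_0)/f(q_0),\qquad w=\langle\Phi,\bar\psi\rangle-\mathcal Cf.$$

Then $\|\Phi\|^2\le\mathcal C$, and $w=O(\delta)$ by Eqs. (8) and (18). Furthermore,

$$\bar\rho_2\ge\|\bar\psi\|^2\ge2f\langle\Phi,\bar\psi\rangle-f^2\|\Phi\|^2\ge\mathcal Cf^2+2fw.$$

It remains to estimate $\int V|w|$. By Eq. (13),

$$hw=\langle(2\mu-A)\Phi,\bar\psi\rangle-\overline{\langle\Phi,W\psi\rangle}.\tag{19}$$

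The first term is $O(\delta)$ for $|x|\le2R$, because $Ae^{-A}\le J^2$.

For the second term, set $\sigma_0=1$ if $d\ge2$ and $\sigma_0=\mu$ if $d=1$. Apply the argument of Eq. (10) to $e^{-A}\psi(q_0)$, holding the relative coordinate fixed. It shows that the square root of the density of particles $3,\dots,N$ in $\Phi$ is at most $Cn^{3/2}\sigma_0$ within distance $2R$ of $X$. Therefore

$$\int_{|x|<2R}\langle\Phi,W\psi\rangle\,dq\le Cn^{3/2}\sigma_0\int_{|x|<2R}dq\int dr_3\,(V_{13}+V_{23})\,u_3.$$

Equation (11) implies $(H_3-3\mu)u_3\le0$ weakly. Test this inequality with a smooth cutoff in the two relative coordinates. The last integral is then bounded by a constant times the local supremum of $u_3$, hence by $Cn^{3/2}\sigma_0$. We conclude that $\int_{|x|<2R}|hw|\le C\delta$.

Finally, test Kato's inequality $h|w|\le|hw|$ with a cutoff $\vartheta(x)\ge0$ that equals one for $|x|\le R$ and is supported in $|x|<2R$. This gives

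$$\int V|w|\le\int\vartheta|hw|+2\int|\Delta\vartheta||w|\le C\delta,$$

and completes the proof of Theorem 2.

### E. Changing the potential at fixed scattering length

Let $V_0,V_1$ be bounded potentials with solutions $f_0,f_1$ and scattering lengths $a_0,a_1$. We interpolate the *solutions*:

$$f_s=(1-s)f_0+sf_1,\qquad V_s=\frac{(1-s)V_0f_0+sV_1f_1}{f_s}.\tag{20}$$

The potential $V_s$ is bounded and nonnegative, and it has the required range and symmetries. Its zero-energy solution is $f_s$, so its scattering length lies between $a_0$ and $a_1$. Theorem 2 therefore holds uniformly in $s$. Differentiation gives

$$\partial_sV_s=(V_1-V_0)f_0f_1/f_s^2.$$

The pressure $P_L(s)=L^{-d}\max_N(\mu N-E_N)$ is a maximum of finitely many smooth functions of $s$, since $N\le CnL^d$ by Appendix B. For almost every $s$, the Hellmann-Feynman theorem gives

$$-\partial_sP_L=\frac12\int(V_1-V_0)f_0f_1\,\frac{\bar\rho_2}{f_s^2}\,dq.\tag{21}$$

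Replace $\bar\rho_2/f_s^2$ by the constant $\mathcal C$. By the Wronskian identity (A2), the result is $O(|a_1-a_0|)$. By Eq. (9), the error of this replacement is at most

$$C\int(V_0+V_1)f_0f_1\big(\delta f_s^{-1/2}+|w|/f_s\big)\,dq.$$

Consider the part containing $V_0$, and recall that $\int V_0f_0\le C$.

- Since $f_1f_s^{-1/2}\le Cs^{-1/2}$, the first term is at most $C\delta s^{-1/2}$.
- For $s\ge\frac12$ we have $f_1/f_s\le2$, so the second term is at most $C\sup|w|\le C\delta$.
- For $s\le\frac12$ we have $V_0f_0/f_s\le2V_s$, so it is at most $C\int V_s|w|\le C\delta$.

The part containing $V_1$ is treated in the same way with $s\to1-s$. All these bounds are integrable in $s$, and hence

$$|P_L(1)-P_L(0)|\le C\delta+C|a_1-a_0|.\tag{22}$$

Take $V_0=\min(V,k)$. For $V_1$ take bounded, $z$-independent approximations to the reference potential, with $a_1\to a$. The transverse motion then separates, so $V_1$ describes a strictly $d$-dimensional gas.

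At fixed $N$ and $L$ the energies converge to those of the limiting potentials. For unbounded potentials this follows from monotone convergence of the forms and compactness. For narrow barriers tending to a $\delta$ function it follows from the one-dimensional Sobolev inequality. The case $a=0$ is a further monotone limit.

The maximizing $N$ are uniformly bounded, so the pressures converge as well. Since the constants in Eq. (22) are uniform, we may pass to these limits and then let $L\to\infty$. The result is

$$|P(\mu)-P_a(\mu)|\le C\delta(\mu).$$

By equivalence of ensembles [19], $e$ is convex and $e(\rho)=\sup_\mu[\mu\rho-P(\mu)]$. A maximizing $\mu$ obeys $0\le\mu\le e(2\rho)/\rho$. Both potentials are dominated by a hard core of radius $R$ in the free directions. The hard-core upper bounds [4,20] give

$$e(2\rho)\le C\rho^2,\quad C\rho^2/|\ln\rho|,\quad C\rho^3\qquad(d=3,2,1).$$

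Thus $n(\mu)\le C\rho$ in every case, and

$$e(\rho)=\mu\rho-P(\mu)\le\mu\rho-P_a(\mu)+C\delta\le e_a(\rho)+C\delta.$$

Exchanging the two gases proves Theorem 1.

### F. Limits of validity

No condensate is assumed, and no relation between $R$ and the trap width is needed. The trap and the potential are, however, held fixed as $\rho\to0$. The crossover in which $\mu$ is comparable to the transverse level spacing is not covered.

An unbounded harmonic potential violates Eq. (2). It is included once it is cut off by walls, at any fixed distance. Attractive interactions and time-dependent problems are outside the present treatment.

For $d=3$ and $d=1$, Eq. (5) reaches the orders at which the energy is expected to depend on more than $a$ [15]. That expectation is not proved here.

## III. EXAMPLES

### A. The homogeneous case

Brooks, Oldenburg, Saint Aubin and Schlein [9] proved that, for every nonzero, nonnegative, radial, compactly supported $V\in L^2(\mathbb R^3)$ and small $\rho a^3$,

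$$e(\rho)\le4\pi a\rho^2\Big[1+\frac{128}{15\sqrt\pi}\sqrt{\rho a^3}+8\Big(\frac{4\pi}3-\sqrt3\Big)\rho a^3\ln(\rho a^3)+C\rho a^3\Big].\tag{23}$$

Every $a>0$ is the scattering length of a bounded square barrier. Theorem 1 therefore extends Eq. (23) to **all radial repulsive potentials of finite range, including hard spheres**. For hard cores, the previous bound [7] contains only the first two terms, with a relative remainder $C(\rho a^3)^{1/2+\eta}$.

The matching third-order lower bound remains open. By Theorem 1 and scaling, a proof for any one potential of this class would establish it for all of them.

### B. 2D regime

For a slab, Eq. (5) states that $g(\rho)$ equals the hard-disk coupling up to $O(\rho\ln^2\rho)$. The two agree to every order in $1/|\ln\rho a^2|$.

For hard disks, Fournais, Girardot, Junge, Morin and Olivieri [10] proved that, for some $\eta>0$,

$$e_a(\rho)=4\pi\rho^2u_0\big[1+(2\gamma_E+\tfrac12+\ln\pi)u_0+O(u_0^{1+\eta})\big].$$

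Here $u_0^{-1}=\big|\ln\big(\rho a^2/|\ln\rho a^2|\big)\big|$ and $\gamma_E$ is Euler's constant. In terms of the self-consistent parameter $u$ quoted in Ref. [1], the confined three-dimensional gas therefore has

$$g(\rho)=8\pi\Big[u+\frac{u^2}2+O(u^{2+\eta})\Big],\qquad\frac1u+\ln u=-\ln(\pi\rho a^2)-2\gamma_E,\tag{24}$$

where $u$ is the small root and $\eta<1$. A constant factor in $a$ changes the $u^2$ term. The product ansatz of Ref. [1], which approximates that factor, must thus be replaced by the exact solution (4).

### C. 1D regime

For hard rods, $e_a=\pi^2\rho^3/[3(1-\rho a)^2]$ exactly. For the Lieb-Liniger gas the same expression holds up to $O(\rho^6)$ [20]. Hence

$$e(\rho)=\frac{\pi^2}3\rho^3\big[1+2\rho a+3(\rho a)^2+O(\rho^3)\big].\tag{25}$$

With a one-point cross section, this settles the first open problem of Ref. [11] for potentials $V:\mathbb R\to[0,\infty]$ of finite range.

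Equation (25) also holds in a waveguide satisfying Eq. (2), for any ratio of range to width and either sign of $a$. The confinement-induced renormalization of the type found in Ref. [2] is contained in $a$. The dilute gas is fermionized here, so $g(\rho)$ describes its equation of state and does not imply a condensate.

## IV. THE INTERACTION ENERGY

Multiplying Eq. (9) by $V$ and integrating gives, for bounded $V$ of any height,

$$\frac{E_{\rm int}}{L^d}=\frac{\mathcal C}2\int Vf^2\,dq+O(\delta).\tag{26}$$

For $d=3$, the integral equals $8\pi(a-b)$, where $b=(4\pi)^{-1}\int|\nabla f|^2$ is the second length used in Ref. [1]. The interaction energy thus depends on $b$ at leading order, while the total energy at fixed $a$ can depend on it only at order $\rho^3$.

## V. CONCLUSIONS

The short-range pair function of a dilute Bose gas is proportional to the zero-energy solution in the trap, with the errors (8) and (9). It follows that the coupling constant depends on the potential and the trap only through the scattering length (4), up to the error (5). Any expansion proved for one potential can be transferred, at this accuracy, to hard cores and to confined geometries. Equations (23)–(25) are three such transfers. Uniform estimates across the dimensional crossover, and an extension to optical lattices, remain to be found.

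## APPENDIX A: THE TWO-BODY PROBLEM

For bounded $V$ we use the following five facts.

**1.** The solution (4) exists, is unique, and satisfies

$$0<f\le C\langle x\rangle,\qquad f\ge F_R(|x|)\ \ (|x|\ge R),\qquad\int Vf\,dq=8\pi a,\ 4\pi,\ 4\quad(d=3,2,1).\tag{A1}$$

**2.** For two potentials,

$$\int(V_1-V_0)f_0f_1\,dq=8\pi(a_1-a_0),\quad4\pi\ln\frac{a_1}{a_0},\quad4(a_1-a_0).\tag{A2}$$

**3.** If $v$ is $s$-wave and polynomially bounded, then

$$|hv|\le\delta\langle x\rangle^4\quad\Longrightarrow\quad v=cf+O(\delta)\ \text{ on }|x|\le2R\text{, for some }c.\tag{A3}$$

**4.** For $d=1$ and $t\ge1$,

$$e^{-th}1\le C\langle x\rangle t^{-1/2},\qquad e^{-th}(1+x^2/t)\le C\langle x\rangle^2t^{-1/2}.\tag{A4}$$

**5.** The ground-state energy of two particles in a large Neumann cube of side $\ell$ in the free directions obeys

$$\varepsilon(\ell)\ge c/\ell^3,\quad c/(\ell^2\ln\ell),\quad c/\ell^2\qquad(d=3,2,1).\tag{A5}$$

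*Proof of (A1) and (A2).* The semigroup $e^{-th}$ describes a diffusion killed at rate $V$. By Eq. (2), each visit to $|x|\le2R$ leads to killing within a fixed time with probability bounded below. Hence $h^{-1}=\int_0^\infty e^{-th}dt$ maps bounded functions supported there to bounded functions. For $d\le2$, recurrence also gives $e^{-th}1\to0$.

Let $\varphi(|x|)$ be smooth, zero for $|x|\le R$, and equal to $F_R$ for $|x|\ge2R$. Then $f=\varphi-h^{-1}h\varphi$ solves $hf=0$.

For any polynomially bounded $s$-wave solution $v$, the part

$$(1-\Pi)v=-\int_0^\infty e^{-th_0}(1-\Pi)Vv\,dt$$

decays exponentially in $|x|$ by Eq. (2). Also $\Pi v=\alpha+\beta F_R$ for $|x|\ge R$. After subtracting a multiple of $f$, the solution is bounded ($d\le2$) or vanishes at infinity ($d=3$). Then $v=e^{-th}v\to0$, which proves uniqueness.

The same limit gives $f\ge0$. The inequality $f\ge e^{-t\sup V}e^{-th_0}f$ then shows that $f$ is locally bounded away from zero. The maximum principle outside $|x|=R$ gives $f\ge F_R$.

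The function $\Pi f$ is radial and subharmonic, so it is at most $F_a(\max(|x|,R))$. Therefore

$$f\le e^{-h_0}f\le Ce^{2\Delta}\Pi f\le C\langle x\rangle.$$

Green's formula on a large ball gives the integrals in Eqs. (A1) and (A2). In particular, $a$ increases with $V$.

*Proof of (A3).* Put $S=hv$. We construct $v_1$ with $h_0v_1=S$ as a sum of two terms. The first is the radial solution of $-2\Delta v_1=\Pi S$ that vanishes at the origin. The second is $\int_0^\infty e^{-th_0}(1-\Pi)S\,dt$. Then $|v_1|\le C\delta\langle x\rangle^6$.

The function $v_2=h^{-1}Vv_1$ is $O(\delta)$, because $h^{-1}V\le1$. Since $h(v-v_1+v_2)=0$, uniqueness gives $v-v_1+v_2=cf$.

*Proof of (A4).* Let $B=\sqrt t>\max(2R,|x|)$, as the other cases are trivial. Optional stopping for $f$ bounds the probability of reaching $|x|=B$ alive by $f(q)/(B-R)\le C\langle x\rangle/B$.

Killing occurs only at $|x|\le R$. The martingale $x_s^2-4s$ therefore bounds the mean time until killing or exit by $(R^2+CB\langle x\rangle)/4$. Markov's inequality gives the first estimate. The second follows from

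$$e^{-th}x^2\le x^2+4\int_0^te^{-sh}1\,ds.$$

*Proof of (A5).* Let $\varphi$ be a function on $|x|<2R$ with mean $m$, and write

$$m\int Vf=\int Vf\varphi-\int Vf(\varphi-m).$$

The first term is at most $C(\int V\varphi^2)^{1/2}$ in modulus. In the second, insert a cutoff in $x$, use $Vf=-h_0f$, and integrate by parts. The local norm of $\nabla f$ is bounded, as one sees by testing $hf=0$ with a cutoff times $f$. The Poincaré inequality then bounds this term by $C\|\nabla\varphi\|$. Consequently,

$$\int_{|x|<2R}\varphi^2\le C\int_{|x|<2R}\big(|\nabla\varphi|^2+V\varphi^2\big).$$

Integration along rays extends this bound to $|x|<\ell/2$, with the constant multiplied by $\ell^3$, $\ell^2\ln\ell$ or $\ell^2$. Integrate over centres of mass in the concentric cube of side $\ell/2$. This controls the norm on a fixed fraction of the two-particle box. The Poincaré inequality in that box, with constant $C\ell^2$, controls the rest.

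## APPENDIX B: BOUNDS ON THE CORRELATION FUNCTIONS

By Eq. (A5), for any fixed $M$ we can tile the torus by cubes of side $\ell\le\mu^{-1/2}$ with

$$\varepsilon(\ell)\ge M\mu,\qquad \ell^{-d}\le C_Mn.$$

Pair off the $N_Q$ particles in each cube $Q$ and drop all other interactions. The energy in the cube is then at least $M\mu(N_Q-1)/2$. Taking $M=4$ and using $E_N\le\mu N$ shows that $N\le CnL^d$.

Let $\theta(x)=e^{-\sqrt\mu|x|}$, with the torus distance. Put $S=\sum_j\theta(x_j)$ and $\chi_i^2=\theta(x_i)S^{k-1}$. Then $|\nabla\chi_i|^2\le C\mu\chi_i^2$. We combine the identity

$$\langle\chi_i\Psi,(H_N-E_N)\chi_i\Psi\rangle=\||\nabla\chi_i|\Psi\|^2$$

with $H_{N-1}\ge E_N-\mu$ for the particles other than $i$. Summing over $i$ gives

$$\int S^{k-1}\sum_i\theta(x_i)\Big(|\nabla_i\Psi|^2+\sum_{j\ne i}V_{ij}\Psi^2\Big)\le C\mu\langle S^k\rangle,\tag{B1}$$

where $\langle\cdot\rangle$ is the ground-state expectation.

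For a fixed assignment of particles to cubes, $\theta(x_i)$ and $S$ vary only by bounded factors. The cube estimate thus bounds the left side of Eq. (B1) from below by

$$cM\mu\big\langle S^{k-1}\big(S-C\mu^{-d/2}\ell^{-d}\big)\big\rangle,$$

with $c$ and $C$ independent of $M$. For large $M$ we obtain $\langle S^k\rangle\le Cn\mu^{-d/2}\langle S^{k-1}\rangle$, and hence $\langle S^k\rangle\le C(n\mu^{-d/2})^k$.

Now take $t=1/\mu$ in Eq. (11), drop the interactions, and apply Jensen's inequality. By Eq. (2), the one-particle heat kernel is at most $C\mu^{d/2}\theta(x-x')$. Hölder's inequality and translation invariance give

$$u_k^2\le C\mu^{kd/2}\langle S^k\rangle\le Cn^k.$$

This is the first bound in Eq. (12).

For $d=1$, the bound $u_2\le Cn^2\langle x\rangle$ follows from Eqs. (11) and (A4) at $t=1/\mu$.

For $k=3,4$, let $m(s)$ be the supremum of $u_k$ over ${\rm diam}\{x_1,x_2,x_3\}\le s$. With a large constant $\Lambda$, put

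$$K=\sup_{s\ge\Lambda^2}m(s)/s^2<\infty.$$

Start three particles within distance $s\ge\Lambda^2$ of each other, and let $t=\Lambda^2s^2\le1/\mu$. Their $x$ coordinates avoid one another up to time $t/2$ with probability at most $C\Lambda^{-3}$ [21]. If two of them meet, that pair survives a further time $t/2$ with probability at most $Ct^{-1/2}\le C\Lambda^{-3}$, by Eq. (A4). The total survival probability is therefore at most $C\Lambda^{-3}$.

Equation (11) and Hölder's inequality with exponents $6/5$ and $6$ now give

$$m(s)\le CKt\,(\Lambda^{-3})^{5/6}=CK\Lambda^{-1/2}s^2\le\tfrac12Ks^2$$

for large $\Lambda$. The supremum defining $K$ must therefore come from $s>1/(\Lambda\sqrt\mu)$. It follows that $K\le\Lambda^2\mu\sup u_k\le C\mu n^{k/2}$, which completes the proof of Eq. (12).
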